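\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\def \qed{\hfill $\square$ \vspace{0.03in}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def \CC{{\mathbb C}}
\def \QQ{{\mathbb Q}}
\def \RR{{\mathbb R}}
\def \ZZ{{\mathbb Z}}
\def \BBC{{\mathcal B}}
\def \KKC{{\mathcal K}}
\def \OOC{{\mathcal O}}
\def \VVC{{\mathcal V}}
\def \dsum{\oplus}
\def \eps{\epsilon}
\def \re{{\rm Re}\,}
\def \im{{\rm Im}\,}
\def \Span{{\rm Span}}

\begin{document}

\title[Cutting and existence of generalized complex structures]{Cutting and existence of generalized complex structures on graph manifolds and solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

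\begin{abstract}
A graph structure on a manifold is a covering by open sets with circle actions, which commute and are jointly free on the overlaps. We show that a closed manifold with a graph structure and an invariant almost complex structure admits a generalized complex structure. The proof cuts the manifold by all the circles at once and builds the structure from the reduced spaces. It follows that every nilmanifold and every solvmanifold of even dimension is generalized complex, including those which have no left-invariant generalized complex structure.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The generalized complex structures of Hitchin \cite{Hitchin} and Gualtieri \cite{Gualtieri} include both the complex and the symplectic structures. A manifold that carries one is almost complex, and a basic problem is to decide when the converse holds. One of the first tests was made on nilmanifolds. Cavalcanti and Gualtieri \cite{CGnil} found a left-invariant structure on every nilmanifold of dimension $6$, and they found a nilmanifold of dimension $8$ which has none. As far as we know, it has remained open whether all nilmanifolds of even dimension, or more generally all solvmanifolds, are generalized complex when invariance is not required. For symplectic structures on nilmanifolds nothing is gained by dropping invariance, because of Nomizu's theorem.

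Hamiltonian reduction and Lerman's cutting \cite{Lerman} were carried over to generalized geometry by Hu \cite{Hu}, who pointed out that a cut only needs a circle action near the place where it is made. There, cutting changes a structure which is already given. We use it to produce a structure on a manifold which is only known to have local circle actions. The results are as follows.

\vspace{0.1in}
\noindent
{\bf Theorem \ref{exist:main}.} {\it Let $M$ be a closed manifold with a graph structure (definition \ref{cut:graph}) and an invariant almost complex structure. Then $M$ admits an untwisted generalized complex structure, which is of symplectic type outside a normal crossing divisor.}

\vspace{0.1in}
\noindent
{\bf Theorem \ref{solv:main}.} {\it Let $G$ be a simply connected solvable Lie group of even dimension and $\Gamma \subset G$ a lattice. Then $\Gamma \backslash G$ admits an untwisted generalized complex structure. In particular, so does every nilmanifold of even dimension.}

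\vspace{0.1in}
The article is organized along the steps of the construction. Let $\dim M = 2n$. In \S\ref{spin} we consider spinors of the form
$$\rho = z_1 \cdots z_{2n} \exp\Big(iF + \sum_{j<l} A_{jl} \frac{dz_j}{z_j}\wedge \frac{dz_l}{z_l}\Big),$$
where $F$ is a closed real $2$-form, the $z_j$ are complex functions and the $A_{jl}$ are constants. Suppose that the $z_j$ are nearly holomorphic and uniformly transverse to $0$ along a distribution of corank $2$, while in the two remaining directions only their phases change. Then the constants can be chosen so that $\rho$ defines a generalized complex structure (proposition \ref{spin:choice}).

Donaldson's method \cite{Donaldson} produces such transverse functions along a distribution of corank $1$, but not in general along one of corank $2$. Cutting removes the extra direction. In \S\ref{cut} we cut $M \times \RR$ by all the circles of the graph structure. The result is a manifold $Y$ of dimension $2n+1$. The reduced spaces form a normal crossing divisor $D \subset Y$, and $M$ is the boundary of an arbitrarily thin neighbourhood of $D$. All the reduced spaces have odd dimension, and by \cite{BEM} they can be made into contact submanifolds. In \S\ref{exist} we apply the contact version of Donaldson's theorem \cite{IMP} to each of them, and then let $M$ shrink onto $D$. In \S\ref{solv} we construct graph structures on torus bundles and solvmanifolds, and give an example which has no global circle action. The appendix contains the results that we quote from contact geometry and from the topology of $GL(m, \ZZ)$.

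Most of the earlier existence results concern dimension $4$. They begin with the surgery of Cavalcanti and Gualtieri \cite{CGsurgery}, and include the constructions of Torres \cite{Torres} and those obtained from singular torus fibrations \cite{CK}. In the other direction, Cavalcanti and Wensink \cite{CW} recently found almost complex $4$-manifolds with neither stable structures nor structures of constant type. Surgeries in higher dimensions are studied in \cite{Sillari}. For nilmanifolds and solvmanifolds, the closest works are \cite{CGnil} and \cite{PMCM}, where existence and non-existence of invariant structures are treated. Our structures change type, and are stable with self-crossings in the sense of Cavalcanti, Klaasse and Witte \cite{CKW}. The description of stable structures by logarithmic $2$-forms comes from \cite{CGstable, Goto, CKW}.

Several other ideas are borrowed. Graph structures are a special case of the $T$-structures of Cheeger and Gromov \cite{CheegerGromov}, and the manifold $Y$ generalizes the plumbing bounded by a graph $3$-manifold. The linear model of \S\ref{spin} imitates the manifolds of Calabi and Eckmann \cite{CE}. Obtaining transversality on several submanifolds in turn, by smaller and smaller perturbations, is a standard part of the theory developed in \cite{Auroux, Mohsen}.

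The existence problem for general almost complex manifolds is not settled here. In particular, all our manifolds have Euler characteristic $0$.

\vspace{0.1in}\noindent
{\bf A note on the notations:}
The letter $i$ is always $\sqrt{-1}$. The functions $z_j$ are indexed by $j, l \in \{1, \ldots, 2n\}$, and $I$ is a set of such indices. The circles are indexed by $p, q \in \{1, \ldots, N\}$, and $P$ is a set of such indices. The Courant bracket is untwisted throughout.

\section{Logarithmic spinors}\label{spin}

\subsection{A pointwise criterion}
We recall from \cite{Gualtieri} that the annihilator of a nowhere vanishing pure spinor $\rho$ is a maximal isotropic subbundle of $(TM \dsum T^*M)\otimes \CC$. It defines a generalized complex structure when it is involutive and the Mukai pairing $(\rho, \bar\rho)$ vanishes nowhere.

Let $A$ be a skew-symmetric complex bilinear form on $\CC^{2n}$, and put
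$$\Omega_A = \sum_{j<l} A_{jl} \frac{dz_j}{z_j}\wedge \frac{dz_l}{z_l}, \qquad \rho_A = z_1 \cdots z_{2n}\, e^{\Omega_A}.$$
Each $dz_j/z_j$ occurs at most once in a monomial of $e^{\Omega_A}$. Thus $\rho_A$ is a polynomial form, and each of its monomials contains either $z_j$ or $dz_j$, for every $j$. Given a smooth map $z : M^{2n} \to \CC^{2n}$ and a real $2$-form $F$ on $M$, let $\rho = e^{iF} \wedge z^*\rho_A$. Up to a nonzero constant, $(\rho, \bar \rho)$ is equal to
\begin{equation}\label{spin:pi}
\Pi_A = |z_1 \cdots z_{2n}|^2\, (F + \im z^*\Omega_A)^n.
\end{equation}
In particular, the value of $\Pi_A$ at a point is a real polynomial in $A$ and in the value of $(z, dz, F)$ at that point. We call the latter the \emph{jet}. Jets and $\Pi_A$ make sense on any real vector space of dimension $2n$.

\begin{lemma}\label{spin:criterion}
Suppose that $dF = 0$ and that $\Pi_A$ vanishes nowhere. Then $\rho$ defines a generalized complex structure. The set $\{z_1\cdots z_{2n} = 0\}$ is a normal crossing divisor, and the structure is of symplectic type on its complement.
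\end{lemma}
{\it Proof:}
At a point where $z_j = 0$ for $j \in I$, the form $(\rho, \bar\rho)$ is divisible by $\bigwedge_{j \in I} dz_j \wedge d\bar z_j$. So these $z_j$ are part of a coordinate system. This gives the normal crossings, and shows that the complement is dense. On the complement $\rho$ is a multiple of $e^{B + i\omega}$, with $B$ and $\omega$ real and closed. There it is pure and its annihilator is involutive. Since $\rho$ vanishes nowhere, both properties extend to $M$ by continuity.
\qed

\subsection{The linear model}
Let $V = \CC^{n-1} \dsum \CC$ with the complex orientation, and write the last coordinate as $a + ib$. Let $F_0$ be the standard K\"ahler form of $\CC^{n-1}$, pulled back to $V$. For complex linear forms $\gamma_I = (\gamma_j)_{j \in I}$ on a Hermitian vector space we put
$$\tau(\gamma_I) = \min \Big\{\Big|\sum_{j \in I} c_j \gamma_j\Big| : c \in \CC^I,\ |c| = 1\Big\}.$$
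This number is positive exactly when the forms are linearly independent. It does not increase when the forms are restricted to a subspace.

\begin{defn}\label{spin:model}
A \emph{model jet} is a jet on $V$ with $F = F_0$ and
\begin{equation}\label{spin:modeleq}
dz_j = \gamma_j + i z_j\, a \quad (j \le n), \qquad dz_j = \gamma_j + i z_j\, b \quad (j > n),
\end{equation}
where the $\gamma_j$ are complex linear forms on $\CC^{n-1}$. For $\eta, C > 0$, we denote by $\KKC(\eta, C)$ the compact set of model jets with $|z_j|, |\gamma_j| \le C$ for all $j$ and
$$|z_I| + \tau(\gamma_I) \geq \eta \quad \text{for all } I \neq \emptyset.$$
\end{defn}

\begin{prop}\label{spin:choice}
For all $\eta, C > 0$ there is a form $A$ such that $\Pi_A > 0$ on a neighbourhood of $\KKC(\eta, C)$ in the space of all jets on $V$.
\end{prop}
{\it Proof:}
We first choose the forms. Let $e_j$ be the standard basis of $\CC^{2n}$ and
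$$u = e_1 + \cdots + e_n, \qquad u' = e_{n+1} + \cdots + e_{2n}, \qquad \kappa = u' - iu.$$
In this proof $I$ ranges over the sets with $|I| \le n-1$. For these, the vectors $u$, $\kappa$ and $e_j$, $j \in I$, are linearly independent. Fix a skew form $A_2$ with $A_2(u, \kappa) = -i$. Let $A_0$ be a generic skew form with $u$ and $\kappa$ in its kernel, so that $A_0$ is nondegenerate on $\CC^I$ whenever $|I|$ is even. Let $A_1$ be a generic skew form close to $A_0$ with $\kappa$ in its kernel. It has the following properties.
\begin{enumerate}
\item If $|I|$ is odd, $A_1$ is nondegenerate on $\CC^I \dsum \CC u$.
\item If $|I|$ is even, the kernel of $A_1$ on $\CC^I \dsum \CC u$ is spanned by a vector $u + c_I$, where $c_I \in \CC^I$ and $|A_2(c_I, \kappa)| < 1$.
\end{enumerate}
The last inequality holds because $c_I \to 0$ as $A_1 \to A_0$. We will take $A = A_1 + sA_2$ with $s > 0$ small.

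Next we compute $\Pi_A$ at a jet in $\KKC(\eta, C)$. Let $I = \{j : z_j = 0\}$. The forms $\gamma_j$, $j \in I$, are independent, so $|I| \le n-1$. Let $H \subset \CC^{n-1}$ be their common kernel, and choose $v_j \in \CC^{n-1}$ with $\gamma_l(v_j) = \delta_{lj}$ for $j, l \in I$. On $V_I = \CC^I \dsum H \dsum \CC$ define, for $t > 0$, the complex linear isomorphism
$$T_t : V_I \to V : (c, v, a + ib) \mapsto \Big(t\sum_{j \in I} c_j v_j + v,\ a+ib\Big).$$
In \eqref{spin:modeleq} replace $z_j$ by $t$ for $j \in I$, and pull \eqref{spin:pi} back by $T_t$. On forms of top degree we have $T_t^* = t^{2|I|}T_1^*$, which cancels the factor $t^{2|I|}$ in \eqref{spin:pi}. Letting $t \to 0$, we find that at the original jet
$$T_1^*\Pi_A = \prod_{j \notin I}|z_j|^2 \cdot \omega_A^n, \qquad \omega_A = F_0|_H + \im \Phi^*A,$$
where $\Phi : V_I \to \CC^{2n}$ is the real linear map
$$\Phi(c, v, a+ib) = c + \sum_{j \notin I} \frac{\gamma_j(v)}{z_j} e_j + i(au + bu').$$
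Since $i(au + bu') = i(a+ib)u + ib\kappa$, the map $\Phi$ is complex linear modulo $\kappa$.

It follows that $\Phi^*A_1$ is complex bilinear. Therefore $\omega = \omega_{A_1}$ satisfies
$$\omega(X, iX) = |v|^2 \geq 0 \quad \text{for } X = (c, v, a+ib).$$
Adding any positive multiple of a K\"ahler form to $\omega$ gives a nondegenerate form, so $\omega^n \geq 0$.

Suppose that $\omega^n = 0$. A vector $X \in \ker \omega$ has $v = 0$. Then the complex linear form $\iota_X\Phi^*A_1$ has zero imaginary part, and so it vanishes. Thus $\ker\omega$ is a complex subspace of $\CC^I \dsum 0 \dsum \CC$, and modulo $\kappa$ the map $\Phi$ embeds it into the kernel of $A_1$ on $\CC^I \dsum \CC u$. By $(1)$ and $(2)$, $|I|$ is even and $\ker \omega$ is the complex line through $X = (ic_I, 0, 1)$. We have $\Phi(X) = i(u + c_I)$ and $\Phi(iX) = i\Phi(X) + i\kappa$, so that
$$\im \Phi^*A_2(X, iX) = -\im A_2(u + c_I, \kappa) = 1 - \im A_2(c_I, \kappa) > 0.$$
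On $V_I/\ker\omega$ the form $\omega$ is nondegenerate, and $\omega^{n-1} > 0$ there by the argument above. Hence
$$\frac{d}{ds}\Big|_{s = 0} \omega_{A_1 + sA_2}^n = n\, \im \Phi^*A_2 \wedge \omega^{n-1} > 0.$$

Write $\Pi_{A_1 + sA_2} = \Pi^0 + s\Pi^1 + O(s^2)$, with coefficients which are polynomials in the jet. We have shown that on $\KKC(\eta, C)$ we have $\Pi^0 \geq 0$, and $\Pi^1 > 0$ wherever $\Pi^0 = 0$. By compactness $\Pi_{A_1 + sA_2} > 0$ on $\KKC(\eta, C)$ for small $s > 0$, and then also on a neighbourhood of it.
\qed

\section{Cutting a graph manifold}\label{cut}

\subsection{Graph structures}
Let $M$ be a closed manifold of dimension $2n$.

\begin{defn}\label{cut:graph}
A \emph{graph structure} on $M$ consists of smooth functions $h_1, \ldots, h_N \geq 0$ such that the sets $U_p = \{h_p > 0\}$ cover $M$, together with an action of a circle $S_p$ on each $U_p$. We require that
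\begin{enumerate}
\item the action of $S_p$ preserves all the functions $h_q$ on $U_p$;
\item on $U_P = \bigcap_{p \in P} U_p$ the circles $S_p$, $p \in P$, commute and define a free action of the torus $T^P = \prod_{p \in P} S_p$.
\end{enumerate}
A tensor on $M$ is \emph{invariant} if its restriction to each $U_p$ is preserved by $S_p$.
\end{defn}

We write $X_p$ for the vector field generating $S_p$. The sets $U_p$ need not be connected.

\subsection{The cut and the reduced spaces}\label{cut:constr}
On $M \times \RR$ we use the functions
$$\mu_p(x, t) = t - h_p(x)$$
in the role of moment maps. By Sard's theorem there are constants $c_p > 0$ such that, for every $P$, the point $(c_p)_{p \in P}$ is a regular value of $(t/h_p)_{p \in P}$ on $U_P \times \RR$. We replace $h_p$ by $c_ph_p$. Then
$$W = \{(x, t) : \mu_p \geq 0 \text{ for all } p\}$$
is a manifold with corners. Its face $\{\mu_p = 0\}$ is compact and lies over $U_p$. The \emph{cut} $Y$ is obtained from $W$ by collapsing the orbits of $S_p$ in this face, for every $p$.

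The smooth structure is defined by reduction, as in \cite{Lerman} and \cite[\S5]{Hu}. Let
$$Y_P = \big\{(x, t, w) \in U_P \times \RR \times \CC^P : \mu_p = |w_p|^2 \text{ for } p \in P,\ \mu_q > 0 \text{ for } q \notin P\big\}/T^P,$$
where $S_p$ acts on $x$ as given and on $w_p$ with weight $-1$. The equations are regular and the action is free, so $Y_P$ is a manifold of dimension $2n+1$. Putting $w_p = \sqrt{\mu_p}$ identifies it with an open subset of $Y$. These subsets cover $Y$ and their smooth structures agree.

The coordinate $w_p$ is a section of a Hermitian line bundle $L_p$. Where $w_p \neq 0$ the bundle is trivialized by $w_p/|w_p|$, so $L_p$ and $w_p$ extend over $Y$, with $|w_p|^2 = \mu_p$. The zero sets $D_p$ of these sections are transversely cut out and form a normal crossing divisor $D = \bigcup_p D_p$. For $P \neq \emptyset$ the \emph{reduced space}
$$D_P = \bigcap_{p \in P} D_p$$
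is a closed manifold of dimension $2n + 1 - 2|P|$, or is empty. The circle $S_p$ still acts near $D_p$, with fixed set $D_p$. Along $D_P$ we have the weight decomposition
\begin{equation}\label{cut:weights}
TY|_{D_P} = TD_P \dsum \bigoplus_{p \in P} N_p.
\end{equation}
The derivative of $w_p$ identifies $N_p$ with $L_p$ and vanishes on the other summands. We regard $N_p$ as a complex line in this way, and $S_p$ acts on it with weight $1$.

Let $w = w_1 \otimes \cdots \otimes w_N$, a section of $L_D = L_1 \otimes \cdots \otimes L_N$.

\begin{lemma}\label{cut:level}
For $\eps > 0$, the hypersurface $M_\eps = \{|w|^2 = \eps\} \subset Y$ is diffeomorphic to $M$. It lies in any given neighbourhood of $D$ when $\eps$ is small.
\end{lemma}
{\it Proof:}
We have $Y \setminus D = \{t > \max_p h_p\}$. For fixed $x$, the function $|w|^2 = \prod_p \mu_p$ increases from $0$ to $\infty$ with positive derivative in $t$. So $M_\eps$ is the graph of a smooth function on $M$. On it $\min_p \mu_p \le \eps^{1/N}$.
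\qed

The next lemma is the only place where the almost complex structure of $M$ is used.

\begin{lemma}\label{cut:stable}
If $M$ has an invariant almost complex structure, then $TY$ has a stable complex structure.
\end{lemma}
{\it Proof:}
Let $\VVC = TM \dsum \RR \dsum \CC^N$ be the pull-back to $W$ of the tangent bundle of $M \times \RR \times \CC^N$, under $(x, t) \mapsto (x, t, \sqrt{\mu_1}, \ldots, \sqrt{\mu_N})$. Over the face $\{\mu_p = 0\}$ the circle $S_p$ acts on $\VVC$, with weight $-1$ on the $p$-th copy of $\CC$. So $\VVC$ descends to a topological vector bundle on $Y$. By the assumption, this bundle is the sum of a complex bundle and a trivial line.

Let $\delta = \min_M \max_p h_p > 0$. A point of $W$ with $\mu_p < \delta$ lies over $U_p$. Choose a smooth function $\chi$ which is $1$ near $0$ and vanishes on $[\delta/2, \infty)$. Consider the following sections of $\VVC$ and $\VVC^*$:
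$$Z_p = \chi(\mu_p) X_p - \frac{\partial}{\partial \arg w_p}, \qquad \lambda_p = d(\mu_p - |w_p|^2).$$
They descend to $Y$. Each of the two families is pointwise independent, and $\lambda_q(Z_p) = 0$. We claim that
$$\Big(\bigcap_p \ker \lambda_p\Big) \Big/ \Span(Z_1, \ldots, Z_N) \simeq TY.$$
At a given point let $P = \{p : \mu_p = 0\}$. Send a nearby solution $(x, t, w)$ of the equations $\mu_p = |w_p|^2$, $1 \le p \le N$, to the class of $(x', t, (w_p)_{p \in P})$ in $Y_P$. Here $x'$ is obtained by rotating $x$ through the angle $\chi(\mu_q) \arg w_q$ in $S_q$, for each $q \notin P$, with $\arg w_q$ near $0$. This map is a submersion, and the $Z_p$ span the kernel of its derivative. This gives the isomorphism at the point. Since $\chi = 1$ near $0$, the same formula with the same $P$ gives the isomorphism at nearby points, so it is continuous.

It follows that $TY \dsum \RR^{2N} \simeq \VVC$.
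\qed

\subsection{Contact forms}
\begin{defn}\label{cut:adapted}
A contact form $\alpha$ on an open subset of $Y$ is \emph{adapted} if, for each $p$, it is $S_p$-invariant near $D_p$ and $d\alpha$ is positive on the lines $N_p$.
\end{defn}

Suppose that a $1$-form $\alpha$ is $T^P$-invariant near $D_P$. Then $\alpha$ vanishes on the $N_p$, and the summands of \eqref{cut:weights} are orthogonal for $d\alpha$. In particular, if $\alpha$ is adapted, then $D_P$ is a contact submanifold and the Reeb field is tangent to it.

\begin{prop}\label{cut:contact}
If $M$ has an invariant almost complex structure, there is an adapted contact form on a neighbourhood of $D$.
\end{prop}
{\it Proof:}
Let $D^{(r)} = \bigcup_{|P| = r} D_P$. We show by descending induction on $r$ that there is an adapted form near $D^{(r)}$ whose stable complex structure extends over $Y$. The set $D^{(n+1)}$ is empty, so lemma \ref{cut:stable} starts the induction.

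Let $\alpha$ be such a form near $D^{(r+1)}$, with the extension $\mathfrak j$, and let $|P| = r$. Adding a complex bundle to a real one induces a homotopy equivalence between the spaces of stable complex structures. So by \eqref{cut:weights}, $\mathfrak j$ induces a stable complex structure on $D_P$, which is the one defined by $\alpha$ near $D^{(r+1)}$. By theorem \ref{app:bem}, it is homotopic, relative to a neighbourhood of $D_P \cap D^{(r+1)}$, to the structure defined by a contact form $\alpha_P$ on $D_P$. This form agrees with $\alpha$ on an open neighbourhood $O \subset D_P$ of $D_P \cap D^{(r+1)}$.

Let $\pi$ be a $T^P$-invariant tubular projection onto $D_P$, and let $(\theta_p)_{p \in P}$ be a connection form for the action of $T^P$ on $U_P$. The form $\mu_p\theta_p$ is smooth on $Y_P$, where it is induced by $|w_p|^2\theta_p + \im(\bar w_p dw_p)$. Its differential is positive on $N_p$, and it vanishes on the other $N_q$. Choose $\psi : D_P \to [0,1]$ which vanishes near $D^{(r+1)}$ and such that $1 - \psi$ is supported in $O$. Near $D_P$ put
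$$\alpha' = (1 - \pi^*\psi)\, \alpha + \pi^*\psi \Big(\pi^*\alpha_P + \sum_{p \in P} \mu_p\theta_p\Big).$$
This form is $T^P$-invariant and restricts to $\alpha_P$. Along $D_P$, the restriction of $d\alpha'$ to $N_p$ is a convex combination of positive forms. Hence $\alpha'$ is contact and adapted near $D_P$, and it equals $\alpha$ near $D^{(r+1)}$.

The different $D_P$ with $|P| = r$ meet only in $D^{(r+1)}$, so these forms fit together on a small neighbourhood of $D^{(r)}$. Over $D^{(r)}$, the resulting stable complex structure is homotopic to $\mathfrak j$. Therefore it extends over $Y$, after the neighbourhood is made smaller.
\qed

We fix such a form $\alpha$. Let $R$ be its Reeb field, $\xi = \ker\alpha$ and $\xi_P = \xi \cap TD_P$. By local averaging and a partition of unity, choose a metric on $\xi$ which is $S_p$-invariant at the points of $D_p$, for all $p$. Polar decomposition then gives a complex structure $J$ on $\xi$ which is compatible with $d\alpha$ and has the same invariance. Along $D_P$ it preserves $\xi_P$ and each $N_p$. On $N_p$ it is the given complex structure, because $d\alpha$ is positive there.

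\section{The existence theorem}\label{exist}

\subsection{Sections over the reduced spaces}
We use the terminology of \S\ref{app:ah}. Thus $L$ is the trivial line bundle with connection $d - i\alpha$, and norms of derivatives are taken in the metric $g_k = k(\alpha^2 + d\alpha(\cdot, J\cdot))$. Fix Hermitian connections on the $L_p$, and give $L_D$ the product connection. Let $E_j$ be the trivial line bundle for $j \le n$, and $E_j = L_D$ for $j > n$.

\begin{prop}\label{exist:sections}
There are $\eta, C > 0$ and, for all large $k$, sections $s_j$ of $E_j \otimes L^k$ near $D$, $1 \le j \le 2n$, such that
\begin{equation}\label{exist:bounds}
|s_j| \le C, \qquad |\nabla s_j| \le C, \qquad |\bar\partial s_j| \le Ck^{-1/2},
\end{equation}
and such that for all nonempty $P$ and $I$,
\begin{equation}\label{exist:trans}
|s_I| + \tau(\partial s_I|_{\xi_P}) \geq \eta \quad \text{on } D_P.
\end{equation}
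\end{prop}
{\it Proof:}
Start with $s_j = 0$ and treat the finitely many pairs $(P, I)$ in turn. At each step the sections are asymptotically holomorphic. So are their restrictions to $D_P$, since $\xi_P$ is $J$-invariant. Apply theorem \ref{app:imp} to the section $s_I|_{D_P}$ of $(\bigoplus_{j \in I} E_j) \otimes L^k$. It gives an arbitrarily small perturbation after which \eqref{exist:trans} holds for this pair, with some $\eta > 0$ independent of $k$. Extend the perturbation by lemma \ref{app:extend} and add it to $s_I$. The left side of \eqref{exist:trans} is a Lipschitz function of $(s, \nabla s|_\xi)$. So if the perturbation is small enough, the estimates for the earlier pairs survive with half their constants.
\qed

\subsection{Shrinking onto the divisor}
\begin{theorem}\label{exist:main}
Let $M$ be a closed manifold with a graph structure and an invariant almost complex structure. Then $M$ admits an untwisted generalized complex structure, which is of symplectic type outside a normal crossing divisor.
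\end{theorem}
{\it Proof:}
Let $\eta$ and $C$ be as in proposition \ref{exist:sections}, and let $A$ be the form given for them by proposition \ref{spin:choice}. We will choose $k$ large, and after that $\eps$ small.

On the complement of $D$ put
$$e = \frac{w}{|w|}, \qquad \phi = \frac{\nabla w}{w} = \sum_p \frac{\nabla w_p}{w_p}, \qquad \vartheta = \im\phi.$$
Then $\nabla e = i\vartheta e$ and $TM_\eps = \ker \re \phi$. Define $F = k\,d\alpha$, and define functions by $z_j = s_j$ for $j \le n$ and $z_j = s_j/e$ for $j > n$. They satisfy
\begin{equation}\label{exist:dz}
\begin{split}
dz_j & = \nabla s_j + iz_j\, k\alpha \qquad \qquad \quad\ \ (j \le n), \\
dz_j & = (\nabla s_j)/e + iz_j\, (k\alpha - \vartheta) \quad (j > n).
\end{split}
\end{equation}
Restrict $z$ and $F$ to $M_\eps$. By lemmas \ref{spin:criterion} and \ref{cut:level}, it is enough to show that $\Pi_A$ has no zeros on $M_\eps$.

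Fix $k$, and suppose that $\Pi_A$ vanishes at points $x_\nu \in M_{\eps_\nu}$ with $\eps_\nu \to 0$. We pass to subsequences freely. So we may assume that $x_\nu \to y \in D$ and that $e(x_\nu)$ converges to a unit vector $e_\infty$. Let $P = \{p : y \in D_p\}$ and $r_\nu = \min_{p \in P}|w_p(x_\nu)|$, so that $r_\nu \to 0$. In unitary frames of the $L_p$ near $y$, we may also assume that
$$r_\nu\, \phi(x_\nu) \to \phi_\infty = \sum_{p \in P} c_p \nabla w_p(y), \qquad \max_p |c_p| = 1.$$
By \eqref{cut:weights} and the choice of $J$, the form $\phi_\infty$ vanishes on $T_yD_P$, and on $\xi_y$ it is complex linear and nonzero. In particular, $\phi : \xi_{x_\nu} \to \CC$ has a real linear right inverse of norm $O(r_\nu)$. We draw three conclusions.
\begin{enumerate}
\item The spaces $H_\nu = \xi_{x_\nu} \cap \ker \phi$ converge to $H_\infty = \xi_y \cap \ker\phi_\infty$. This is a complex subspace of dimension $n-1$ which contains $\xi_P$.
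\item There are $v_\nu \in \xi_{x_\nu}$ with $\phi(v_\nu) = i$ and $v_\nu \to 0$.
\item There are vectors $R_\nu$ at $x_\nu$ with $\alpha(R_\nu) = 1$, $\phi(R_\nu) = 0$ and $R_\nu \to R_y$.
\end{enumerate}
For $(3)$, note that $r_\nu\phi(R) \to \phi_\infty(R_y) = 0$ because $R$ is tangent to $D_P$. We then subtract from $R$ the image of $\phi(R)$ under the right inverse.

Choose real linear isomorphisms $\CC^{n-1} \to H_\nu$ which converge to a $g_k$-unitary isomorphism $\CC^{n-1} \to H_\infty$. Extend them to isomorphisms $T_\nu : V \to T_{x_\nu}M_{\eps_\nu}$ by
$$T_\nu(0, a + ib) = a\,(k^{-1}R_\nu + v_\nu) - b\, v_\nu.$$
Then we have, exactly,
$$T_\nu^*(k\alpha) = a, \qquad T_\nu^*(k\alpha - \vartheta) = b.$$
As maps into $TY$ the $T_\nu$ converge, and the limit sends $(0, a+ib)$ to $ak^{-1}R_y$. Since $\iota_R d\alpha = 0$, it follows that $T_\nu^*F \to F_0$.

By \eqref{exist:dz}, the jets at $x_\nu$, pulled back by $T_\nu$, converge to a jet on $V$. By continuity $\Pi_A$ vanishes at this jet. We compare it with the model jet given by $z_j = s_j(y)$ and $\gamma_j = \partial s_j(y)|_{H_\infty}$, where $L_D$ is trivialized at $y$ by $e_\infty$. Since $H_\infty \supset \xi_P$, the estimates \eqref{exist:bounds} and \eqref{exist:trans} show that this model jet lies in $\KKC(\eta, C)$. The two jets differ only in $dz_j$, by the terms
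$$\bar\partial s_j|_{H_\infty} + a\, \nabla s_j(k^{-1}R_y).$$
The $g_k$-length of $k^{-1}R_y$ is $k^{-1/2}$, so these terms have norm at most $2Ck^{-1/2}$. The neighbourhood in proposition \ref{spin:choice} does not depend on $k$. For large $k$ the limit jet therefore lies in it, which is a contradiction.
\qed

\begin{remark}
{\rm The order of the two limits matters. The sections vary on the scale $k^{-1/2}$. When $\eps$ is small, the phase of $w$ turns once in a much shorter distance, over which the sections are nearly constant. This is why no transversality has to be arranged in that direction. The structure obtained is not claimed to be invariant.}
\end{remark}

\section{Torus bundles and solvmanifolds}\label{solv}

\subsection{Affine torus bundles}
A free circle action is a graph structure with $N = 1$. So theorem \ref{exist:main} applies to every principal circle bundle over a closed almost contact manifold. It also applies to $\Gamma\backslash G$ when $G$ is a connected Lie group of even dimension containing a circle $S$, and $\Gamma$ is a torsion-free cocompact lattice. Indeed, $S$ acts freely on the right, and the Lie algebra of $G$ has a complex structure invariant under the adjoint action of $S$.

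More generally, let $M \to X$ be an \emph{affine torus bundle}, that is, a $T^m$-bundle with structure group $T^m \rtimes GL(m, \ZZ)$. Its \emph{monodromy} is the local system on $X$ formed by the lattices of the fibres. Locally on $X$, the torus acts on $M$ by translations.

\begin{prop}\label{solv:bundle}
Let $M \to X$ be an affine $T^m$-bundle over a closed manifold. Suppose that its monodromy is pulled back from a CW complex of dimension less than $m$. Then $M$ has a graph structure whose circles act by translations. If $M$ has an almost complex structure invariant under the local translations, then it is generalized complex.
\end{prop}
{\it Proof:}
We may assume that $X$ is connected. Let $\BBC_m$ be the complex of partial bases of $\ZZ^m$. It is $(m-2)$-connected by theorem \ref{app:bases}. So the flat bundle with fibre $\BBC_m$ associated to the monodromy has a section over the CW complex, and hence over $X$. This section is a $\pi_1(X)$-equivariant map $f : \tilde X \to \BBC_m$ from the universal cover.

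For a simplex $\sigma$ of $\BBC_m$, let $O_\sigma$ be the open star of its barycentre in the barycentric subdivision. Let $v_\sigma \in \ZZ^m$ be the sum of its vertices. For fixed $p \in \{1, \ldots, m\}$, the sets $O_\sigma$ with $|\sigma| = p$ are disjoint. Over $f^{-1}(O_\sigma)$, let $S_p$ act by translations in the direction $v_\sigma$. By equivariance, this defines a circle action on the part $U_p$ of $M$ lying over an open subset of $X$. The sets $U_p$ cover $M$. Let $h_p \geq 0$ be a smooth function on $X$ which is positive exactly on that open subset.

Several stars have a common point only when the simplices form a chain $\sigma_1 \subsetneq \cdots \subsetneq \sigma_r$. In that case $v_{\sigma_1}, \ldots, v_{\sigma_r}$ are part of a basis of $\ZZ^m$, so the corresponding torus acts freely. This is the required graph structure. The last statement follows from theorem \ref{exist:main}.
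\qed

\subsection{Solvmanifolds}
The bound on the dimension in proposition \ref{solv:bundle} is supplied by Dirichlet's unit theorem.

\begin{theorem}\label{solv:main}
Let $G$ be a simply connected solvable Lie group of even dimension and $\Gamma \subset G$ a lattice. Then $\Gamma \backslash G$ admits an untwisted generalized complex structure. In particular, so does every nilmanifold of even dimension.
\end{theorem}
{\it Proof:}
We may assume that $\dim G > 0$. Let $G_0$ be the nilradical of $G$ and $Z$ the centre of $G_0$, which is a nonzero vector group. We use the theorems of Malcev and Mostow \cite[Chapters II and III]{Raghunathan}. They say that $M = \Gamma\backslash G$ is compact, that $\Lambda = \Gamma \cap Z$ is a lattice in $Z$, and that the image of $\Gamma$ in the vector group $G/G_0$ is a lattice $\ZZ^r$. Conjugation defines an action of $G/G_0$ on $Z$, and $\ZZ^r$ preserves $\Lambda$.

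Choose an irreducible $\QQ[\ZZ^r]$-submodule of $\Lambda \otimes \QQ$. Its annihilator is a maximal ideal $\mathfrak m$, and $K = \QQ[\ZZ^r]/\mathfrak m$ is a number field. Suppose that $K$ has $r_1$ real and $r_2$ complex places. Let $Q \subset \Lambda \otimes \QQ$ be the space of all vectors annihilated by $\mathfrak m$, and let $d = \dim_K Q$. Then
$$m = \dim_\QQ Q = d\,(r_1 + 2r_2).$$
The group $\ZZ^r$ acts on $Q$ through a subgroup $\Delta \subset K^\times$. Since $\Delta$ preserves the lattice $\Lambda \cap Q$, it consists of units. By Dirichlet's theorem, the least number $g$ of generators of $\Delta$ is at most $r_1 + r_2$, and it is at most $r_1 + r_2 - 1$ if $\Delta$ is torsion-free.

We claim that $g < m$. This is clear if $d \geq 2$ or $r_2 \geq 1$. Otherwise $d = 1$ and $K$ is totally real. Choose an embedding $K \subset \RR$, and consider the resulting real character of $\ZZ^r$. Its eigenspace in $Z$ is annihilated by $\mathfrak m$, so it lies in $Q \otimes \RR$ and is a line. The connected abelian group $G/G_0$ preserves this line, and therefore acts on it by positive numbers. Thus $\Delta \subset \RR_{>0}$ is torsion-free, and $g \le r_1 - 1 < m$.

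The subgroup $Z' = Q \otimes \RR$ of $Z$ is normalized by $\Gamma$, and $\Lambda' = \Gamma \cap Z'$ is a lattice in it. Left multiplication makes $\Lambda'\backslash G \to Z'\backslash G$ a principal $T^m$-bundle. The group $\Gamma/\Lambda'$ acts freely on $Z'\backslash G$. It acts properly, because it does so on $\Lambda'\backslash G$ and the fibres are compact. So $M$ is an affine $T^m$-bundle over a closed manifold $X$, with monodromy
$$\pi_1(X) = \Gamma/\Lambda' \to \ZZ^r \to \Delta.$$
Since $\ZZ^r$ is free abelian, the second map lifts through a surjection $\ZZ^g \to \Delta$. Hence the monodromy is pulled back from the torus $T^g$, whose dimension is less than $m$.

Any left-invariant almost complex structure on $G$ descends to $M$. It is invariant under the local translations, since these are left multiplications. Proposition \ref{solv:bundle} now applies.
\qed

\begin{remark}
{\rm The theorem applies to the $8$-dimensional nilmanifold of \cite{CGnil}. So a nilmanifold can be generalized complex without having a left-invariant generalized complex structure.}
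\end{remark}

\subsection{Example: mapping tori of toral automorphisms}
Let $m \geq 3$ be odd, and let $M$ be the mapping torus of $B \in SL(m, \ZZ)$ acting on $T^m$. The tangent bundle of $M$, taken modulo translations, is an oriented bundle of even rank over the circle. It therefore has a complex structure, and $M$ is generalized complex by proposition \ref{solv:bundle}.

For instance, let $B$ be the companion matrix of $x^m - x - 1$, so that $Be_1 = e_2$. A graph structure with two circles is easy to see. Cover the base by two arcs. Over the first arc translate in the direction $e_1$. Seen from the second arc, this direction is $e_1$ at one end and $e_2$ at the other. Over the second arc we may then translate in the direction $e_1 + e_2$.

The number $1$ is not a root of $x^m - x - 1$. If both $\lambda$ and $\lambda^{-1}$ were roots, we would get $\lambda^2 + \lambda + 1 = 0$ and then $\lambda^{m-2} = -1$, which is impossible for a cube root of unity. So the Wang sequence gives $b_2(M) = 0$, and $M$ is not symplectic. There is a real root greater than $1$, so $B$ has infinite order and $\pi_1(M)$ has trivial centre. Since $M$ is aspherical, it has no nontrivial circle action \cite{ConnerRaymond}.

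\section{Appendix}\label{app}

\subsection{Existence of contact forms}
A contact form on a manifold $Q$ determines a stable complex structure, up to a contractible choice, through the splitting $TQ \dsum \RR = \xi \dsum \CC$.

\begin{theorem}\label{app:bem}
Let $Q$ be a closed manifold of dimension $2d+1$ and $Q_0 \subset Q$ a closed subset. Suppose that a stable complex structure on $Q$ is defined near $Q_0$ by a contact form $\alpha$. Then it is homotopic, relative to a neighbourhood of $Q_0$, to one defined by a contact form on $Q$ which equals $\alpha$ near $Q_0$.
\end{theorem}
For almost contact structures this is the theorem of Borman, Eliashberg and Murphy \cite[Theorem 1.1]{BEM}, and it is trivial in dimension $1$. The stable version follows because the map
$$SO(2d+1)/U(d) = SO(2d+2)/U(d+1) \to SO/U$$
is $(2d+1)$-connected. So the stable structure can first be deformed to an almost contact structure, relative to a neighbourhood of $Q_0$.

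\subsection{Asymptotically holomorphic sections}\label{app:ah}
Let $\alpha$ be a contact form, and $J$ a complex structure on $\xi = \ker\alpha$ compatible with $d\alpha$. Let $g = \alpha^2 + d\alpha(\cdot, J\cdot)$ and $g_k = kg$. Let $L$ be the trivial Hermitian line bundle with connection $d - i\alpha$, and $E$ a fixed Hermitian bundle with connection. For a section $s$ of $E \otimes L^k$, write $\nabla s|_\xi = \partial s + \bar\partial s$ for the decomposition into complex linear and antilinear parts. Norms are taken in $g_k$, and we put
$$\|s\| = \sup\big(|s| + \big|\nabla s|_\xi\big|\big).$$
A sequence of sections, indexed by $k$, is \emph{asymptotically holomorphic} if
$$|s| + |\nabla s| + |\nabla^2 s| = O(1), \qquad |\bar\partial s| + |\nabla\bar\partial s| = O(k^{-1/2}).$$
The following is the transversality theorem of Ibort, Mart\'inez-Torres and Presas \cite{IMP}; see also \cite{Mohsen}.

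\begin{theorem}\label{app:imp}
Let $s$ be an asymptotically holomorphic sequence of sections of $E \otimes L^k$ on a closed contact manifold, and let $\delta > 0$. There are $\eta > 0$ and an asymptotically holomorphic sequence $s'$ such that, for large $k$,
$$\|s' - s\| \le \delta \quad \text{and} \quad |s'| + \tau(\partial s') \geq \eta \text{ everywhere}.$$
\end{theorem}
Here $\tau$ is computed in a unitary frame. When the rank of $E$ exceeds the complex rank of $\xi$, the conclusion reads $|s'| \geq \eta$. In dimension $1$ the statement is elementary: a path of bounded speed in $\CC$ is diverted around a small disc centred at $0$.

We also use the standard Gaussian extension from a submanifold.

\begin{lemma}\label{app:extend}
Let $Q$ be a closed contact submanifold, tangent to the Reeb field, such that $\xi \cap TQ$ is $J$-invariant. An asymptotically holomorphic sequence $s$ on $Q$ extends to an asymptotically holomorphic sequence $\tilde s$, supported near $Q$, with
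$$\|\tilde s\| \le c\|s\| + O(k^{-1/2}).$$
The constant $c$ does not depend on the sequence.
\end{lemma}
{\it Proof:}
The normal bundle $N_Q$ is a complex subbundle of $\xi|_Q$. Identify a neighbourhood of $Q$ with a disc bundle in $N_Q$ by the exponential map. Let $\pi$ be the projection and $v$ the fibre variable. A unitary connection on $N_Q$ splits the tangent bundle as $\pi^*TQ \dsum \pi^*N_Q$, and so defines split versions of $\xi$, $J$ and $g$. They differ from the true ones by $O(|v|)$.

Radial parallel transport identifies $E \otimes L^k$ with the pull-back of its restriction to $Q$. In this identification the connection is
$$\pi^*\nabla - \frac{ik}{2}\, \omega_N(v, dv) + k\,O(|v|^2) + O(|v|),$$
where $\omega_N = d\alpha|_{N_Q}$ and $dv$ is the vertical projection. The error terms are smooth forms independent of $k$, apart from the displayed factor. Put $\tilde s = \beta\, e^{-k|v|^2/4}\pi^*s$, where $\beta$ is a fixed cut-off function equal to $1$ near $Q$.

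First ignore $\beta$, and use the split structures and the first two terms of the connection. The Gaussian is then holomorphic along the fibres and constant in horizontal directions. So $\bar\partial \tilde s = e^{-k|v|^2/4}\pi^*\bar\partial s$, the first two derivatives of $\tilde s$ are bounded, and $\|\tilde s\| \le c\|s\|$. The neglected contributions to $\nabla\tilde s|_\xi$ and $\bar\partial\tilde s$, and their first derivatives, have $g_k$-norm at most $k^{-1/2}e^{-k|v|^2/4}$ times a polynomial in $\sqrt{k}|v|$. They are therefore $O(k^{-1/2})$.
\qed

\subsection{Partial bases}
Let $\BBC_m$ be the simplicial complex whose simplices are the nonempty subsets of bases of $\ZZ^m$. The group $GL(m, \ZZ)$ acts on it. The following is due to Maazen \cite{Maazen}; see also \cite{vdK}.

\begin{theorem}\label{app:bases}
The complex $\BBC_m$ is $(m-2)$-connected.
\end{theorem}

\end{document}
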